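\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\logep}{\left|\log\e\right|}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Scroll waves]{Scroll waves and the complex Ginzburg-Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

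\begin{abstract}
We prove that the filaments of scroll waves move by their curvature in the three-dimensional complex Ginzburg-Landau equation. The result holds for any linear dispersion and any twist $q$ with $|q\log\e|$ below the screening threshold $\pi/2$. The equation is not variational, and each filament acts as a source of phase, whose strength we compute. Knots and links are allowed, and the convergence comes with a rate. The main tool is an explicit bound on the velocity of the filament after averaging at any scale above the core size.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T^3$ be a flat torus, and consider the complex Ginzburg-Landau equation
\begin{equation}\label{cgl}
(1+i\beta)\p_t u=\Delta u+N(u),\qquad N(u)=\frac{1+iq}{\e^2}(1-|u|^2)u,
\end{equation}
for $u:\T^3\times[0,T]\to\C$. The dispersion $\beta\in\R$ is fixed, the core size $\e$ tends to zero, and the \emph{twist} $q=q_\e$ obeys
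\begin{equation}\label{regime}
q\logep\to\mu\in\left(-\tfrac\pi2,\tfrac\pi2\right).
\end{equation}
Equation \eqref{cgl} describes a spatially extended medium near the onset of oscillations \cite{AK}. It is usually written as
\begin{equation}\label{standard}
\p_{t'}A=(1+ib)\Delta A+\tilde\e^{-2}\left(A-(1+ic)|A|^2A\right).
\end{equation}
If $1+bc>0$, the substitution $u=e^{ict'/\tilde\e^2}A$ turns \eqref{standard} into \eqref{cgl} with
\[
t=(1+b^2)t',\qquad \beta=-b,\qquad q=\frac{c-b}{1+bc},\qquad \e^2=\frac{1+b^2}{1+bc}\,\tilde\e^2 .
\]

We write $(v,w)=\re(\bar vw)$ and use the quantities
\begin{align*}
\text{energy}\quad &E_\e(u)=\int\tfrac12|\nabla u|^2+\tfrac1{4\e^2}(1-|u|^2)^2,\\
\text{current}\quad &j(u)=(iu,\nabla u).
\end{align*}
Along solutions,
\begin{equation}\label{energy}
\frac{d}{dt}E_\e(u)=-\int|\p_tu|^2+\frac q{\e^2}\int(1-|u|^2)(iu,\p_tu).
\end{equation}
The last term has no sign. In the presence of a vortex, the factor multiplying $(iu,\p_tu)$ has $L^2$ norm of order $|q|/\e$, so the dissipation does not absorb it.

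\subsection{Filament dynamics and scroll waves}
When $q=\beta=0$, the zeros of $u$ lie near curves whose normal velocity $V$ equals their curvature vector:
\begin{equation}\label{csf}
V=\kappa .
\end{equation}
Jerrard-Soner \cite{JSo} and Lin \cite{Lin} proved this for as long as the limiting flow is smooth. Bethuel-Orlandi-Smets \cite{BOS} obtained a Brakke flow for all times from an energy bound alone. These proofs start from \eqref{energy} with $q=0$. For the Gross-Pitaevskii equation, which is Hamiltonian, del Pino-Juneman-Musso-Wei \cite{DJMW} recently constructed solutions along any smooth binormal flow of closed embedded curves.

When $q\ne0$, a planar vortex becomes a \emph{spiral wave}, and a vortex line becomes the filament of a \emph{scroll wave}. Keener \cite{Keener} and Biktashev-Holden-Zhang \cite{BHZ} derived equations of motion for such filaments from formal solvability conditions. For \eqref{standard}, Gabbay-Ott-Guzdar \cite{GOG} found formally that the velocity is $(1+b^2)\kappa$, with no binormal drift. In our units this is again \eqref{csf}. We know of no proof of this law for $q\neq0$. The closest rigorous results concern a single planar spiral: its existence and wavenumber \cite{ABS}, and its spectrum and persistence \cite{SS}.

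The scaling \eqref{regime} comes from the formal theory of planar spirals due to Hagan \cite{Hagan} and Aguareles-Chapman-Witelski \cite{ACW1,ACW2}. At distance $r$ from the core, the radial derivative of the phase is close to $-\tan(q\log(r/\e))/r$. This expression blows up at the \emph{screening length} $\e e^{\pi/(2|q|)}$, and \eqref{regime} says that the screening length exceeds the size of the domain. For $\mu\ne0$ the twist matters at leading order. The level sets of the phase wind into logarithmic spirals, and the energy per unit length of filament is multiplied by $\tan\mu/\mu$.

\subsection{Results}
We identify $\R^2$ with $\C$ and write $y=|y|e^{i\theta}$. Fix a smooth cutoff $\zeta$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put $\zeta_\ell(y)=\zeta(|y|/\ell)$. In Section~\ref{sec:wave} we construct an exact planar spiral $S_\e$, a solution of $\Delta S_\e+N(S_\e)=0$ in $B_2$. Away from the origin it converges to
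\[
S_\star(y)=e^{i(\theta-\tan\mu\,\log|y|)} .
\]

Let $\Sigma$ be a finite union of circles, and let $\Gamma_t=\gamma^\star(\Sigma,t)$, $0\le t\le T$, be a smooth embedded solution of \eqref{csf} in $\T^3$, with unit tangent $\bt$. Choose a smooth orthonormal frame $(n_1,n_2,\bt)$ of positive orientation. It defines a coordinate $Y(x,t)\in\C$ on the normal discs of a tube $\{|Y|<2\varrho_0\}$, with $\varrho_0\le\frac12$. We assume that $S_\star(Y)$ extends to a smooth $S^1$-valued map $U_\star$ on $\{(x,t):x\notin\Gamma_t\}$. A suitable frame achieves this whenever $\Gamma_0$ bounds an oriented surface, for instance for any link in a ball. At $t=0$ we insert the cores by setting
\[
U_\e=U_\star\exp\big(\zeta_{\varrho_0}(Y)\log(S_\e/S_\star)(Y)\big),
\]
with the branch of the logarithm that tends to zero. We consider initial data
\begin{equation}\label{data}
u_\e(0)=e^{i\psi_0}(U_\e+\eta_\e),\qquad
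|\nabla^k\eta_\e|\le\frac{C_0\,\e^2}{(\e+\dist(x,\Gamma_0))^{1+k}}\quad(k=0,1,2).
\end{equation}
Here $\eta_\e\in C^2(\T^3;\C)$, and $\psi_0\in C^2(\T^3;\R)$ is arbitrary. The symbol $\lesssim$ hides constants that depend only on $\beta$, $\mu$, $C_0$, $\psi_0$, the limiting objects just chosen, and the exponent $\vartheta$ below. We always take $\e$ small.

\begin{theorem}\label{thm:motion}
Assume \eqref{regime} and \eqref{data}, and let $0<\vartheta<1$. For small $\e$ the solution $u_\e$ of \eqref{cgl} exists on $[0,T]$. Its zero set at time $t$ is a normal graph $\gamma_\e(\Sigma,t)$ over $\Gamma_t$, and
\begin{equation}\label{rate}
\sup_{\Sigma\times[0,T]}|\gamma_\e-\gamma^\star|\lesssim\logep^{-\vartheta},
\qquad
\sup_{\Sigma\times[0,T]}|\p_z\gamma_\e-\p_z\gamma^\star|\to0 ,
\end{equation}
where $z$ is the parameter on $\Sigma$. On each normal disc of the zero set, of a fixed small radius, $u_\e$ differs from a rotated copy of $S_\e(y)$ by at most $(\e+|y|)^{1/2}$.
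\end{theorem}

In the variables of \eqref{standard}, a circular scroll ring therefore shrinks according to $R^2=R_0^2-2(1+b^2)t'$, as predicted in \cite{GOG}. The twist does not enter the limiting motion, but it determines the waves that the filament emits.

\begin{theorem}\label{thm:phase}
There is a unique map $u_\star=U_\star e^{i\psi_\star}$, with $\psi_\star$ continuous on $\T^3\times[0,T]$ and $\psi_\star(0)=\psi_0$, whose phase solves the heat equation off $\Gamma_t$. Under the assumptions of Theorem~\ref{thm:motion}, $u_\e\to u_\star$ uniformly on compact subsets of $\{x\notin\Gamma_t\}$. In the sense of distributions,
\begin{equation}\label{source}
(iu_\star,\p_tu_\star)-\operatorname{div}j(u_\star)=2\pi\tan\mu\ \mathcal H^1|_{\Gamma_t}.
\end{equation}
\end{theorem}

In particular, the spatial mean of the angular frequency $(iu_\star,\p_tu_\star)$ equals $2\pi\tan\mu$ times the length of filament per unit volume.

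\subsection{Discussion}
The new case is $q\neq0$. The formal derivations \cite{Keener,BHZ,GOG} keep the nonvariational parameters fixed, so that the radius of curvature is large compared with the wavelength. We do not prove the law in that regime, nor at $|\mu|=\pi/2$. There the emitted waves have a large phase gradient, and beyond the threshold they collide along shocks.

We also need the spiral arms to be present in the initial data, and we stop before the flow \eqref{csf} becomes singular or ceases to be embedded. The variational theory of \cite{BOS} has neither restriction. It rests on a monotonicity formula for which we have no substitute.

\subsection{Method}
The idea of averaging in time comes from Kurzke-Spirn \cite{KS}, who built on Jerrard-Spirn \cite{JSp}. They compare planar vortices with the limiting motion at fixed $\e$ by testing a local identity near each core. The errors that are quadratic in the deviation from the model configuration are bounded by an excess. The linear errors are too large at any given instant, but they become small after averaging over a short time. A Gronwall inequality for the averaged position and a continuity argument complete their proof.

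Their excess is an energy, which \eqref{energy} does not control here. We use instead a H\"older norm, of exponent $\alpha>\frac12$, that compares $u$ with the straight scroll wave tangent to its zero set. We test the equation against the adjoint translation modes of $S_\e$, as in Keener's formal argument. The quadratic errors are integrable across all scales because $\alpha>\frac12$. The linear errors are derivatives in time or along the filament, so we average in both variables. For the filament averaged at parabolic scale $\ell$ this gives
\begin{equation}\label{introkey}
|V_\ell-\kappa_\ell|\lesssim\frac{\ell^{\alpha-1}}{\log(\ell/\e)}+\ell^{2\alpha-1}.
\end{equation}
At the scale $\ell=\logep^{-1/\alpha}$, Gronwall's inequality turns \eqref{introkey} into \eqref{rate}. At smaller scales, \eqref{introkey} improves the trivial bound $\ell^{\alpha-1}$. This allows us to recover the bound on the excess by a blow-up argument in the manner of Simon \cite{Simon}.

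Section~\ref{sec:wave} constructs the spiral and its adjoint modes. Section~\ref{sec:linear} gives interior estimates and a Liouville theorem. The excess is defined in Section~\ref{sec:local}, and \eqref{introkey} is proved in Section~\ref{sec:velocity}. Both theorems follow in Section~\ref{sec:proof}.

\section{The planar spiral}\label{sec:wave}

Let $S_0=f_0(|y|)e^{i\theta}$ be the degree-one solution of $\Delta S_0+(1-|S_0|^2)S_0=0$ on $\R^2$, and put
\[
\cL_0\phi=\Delta_y\phi+(1-f_0^2)\phi-2(S_0,\phi)S_0 .
\]
We use the following known facts.

\begin{proposition}[Mironescu \cite{Mir}, Pacard-Rivi\`ere {\cite[Chapter 3]{PR}}, del Pino-Felmer-Kowalczyk \cite{DFK}]\label{prop:nondeg}
The form $B(\phi)=-\int(\cL_0\phi,\phi)$ is nonnegative on $H^2(\R^2;\C)$. Every bounded solution of $\cL_0\phi=0$ is a real linear combination of $iS_0$, $\p_1S_0$ and $\p_2S_0$.
\end{proposition}

No nonzero combination of these three functions lies in $L^2$. In the proofs of this section $r=|y|$, and lengths are measured in units of $\e$.

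\begin{lemma}\label{lem:profile}
There is a smooth solution $S=f(r)e^{i(\theta+\varphi(r))}$ of
\[
\Delta S+(1+iq)(1-|S|^2)S=0\quad\text{in }B_{2/\e}
\]
with $\varphi(0)=0$ and $\min(r,1)\lesssim f\le1$. Put $m=r\varphi'$. For $1\le r\le2/\e$ and $k\ge0$,
\[
|\p_r^k(1-f)|\le C_kr^{-2-k},\quad |m+\tan(q\log r)|\lesssim|q|,\quad |\p_r^{k+1}m|\le C_k|q|r^{-1-k}.
\]
Moreover $S\to S_0$ in $C^\infty_{loc}(\R^2)$ as $\e\to0$.
\end{lemma}

\begin{proof}
The equation is equivalent to
\begin{equation}\label{odes}
f''+\frac{f'}r-\frac{1+m^2}{r^2}f+(1-f^2)f=0,\qquad (f^2m)'=-qrf^2(1-f^2).
\end{equation}

1. Fix $\mu_1\in(|\mu|,\frac\pi2)$ and $M=\tan\mu_1$. Let $m$ be continuous on $[0,\infty)$ with $|m|\le M\min(r,1)$. For the first equation in \eqref{odes}, the constant $1$ is a supersolution. The Ginzburg-Landau profile of any integer degree $n\ge\sqrt{1+M^2}$ is a subsolution. Hence there is a solution $f$ between them. It satisfies $f\simeq r$ for $r\le1$ and $1-f\lesssim r^{-2}$ for $r\geq1$, and then $|f'|\lesssim r^{-2}$ by the equation and interpolation. These constants depend only on $M$.

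The ratio $\mathsf z=f_1/f_2$ of two such solutions satisfies $(rf_2^2\mathsf z')'=rf_2^4\mathsf z(\mathsf z^2-1)$. Since $rf_2^2\mathsf z'\to0$ at the origin and $\mathsf z\to1$ at infinity, $\mathsf z\equiv1$. Thus $f$ is unique, and by compactness it depends continuously on $m$.

2. Define $\tilde m(r)=-qf(r)^{-2}\int_0^rtf^2(1-f^2)\,dt$. Then $|\tilde m|\lesssim|q|r^2$ for $r\le1$. The first equation in \eqref{odes} gives
\[
tf^2(1-f^2)=(1+m^2)f^2/t+tf'^2-(tff')',
\]
and therefore
\begin{equation}\label{mtilde}
\tilde m(r)=-q\int_1^r(1+m^2)\frac{dt}t+O(q)\qquad(r\ge1).
\end{equation}
Let $\bar m=r\tan(A|q|)$ on $[0,1]$ and $\bar m=\tan(|q|(A+\log r))$ on $[1,4/\e]$. Choose $A$ larger than the constants in the two bounds on $\tilde m$. For small $\e$ we have $\bar m\le M\min(r,1)$. Since $r\bar m'=|q|(1+\bar m^2)$ for $r>1$, the map $m\mapsto\tilde m$ preserves the set $\{|m|\le\bar m\}$ in $C([0,4/\e])$. Here $m$ is extended by a constant beyond $4/\e$. The map is continuous and compact, so it has a fixed point. Gronwall's inequality applied to \eqref{mtilde} gives the estimate on $m$.

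3. We have $m'=-2mf'/f-qr(1-f^2)$, so $|m'|\lesssim|q|/r$. Suppose the asserted bounds hold for the derivatives of $f$ of order less than $k$ and for those of $m$ of order at most $k$. Then $g=f^{(k)}$ solves
\[
g''+g'/r-(2+O(r^{-2}))g=O(r^{-2-k}).
\]
The maximum principle on intervals of length proportional to $r$ gives $|g|+|g'|\lesssim r^{-2-k}$. The formula for $m'$ then bounds $m^{(k+1)}$.

Finally, $S$ is bounded, so it is smooth across the origin. Since $q\to0$ and $m\to0$ locally, the uniqueness in Step 1 gives $S\to S_0$.
\end{proof}

We set $S_\e(y)=e^{-i\varphi(1/\e)}S(y/\e)$. Then
\begin{equation}\label{Sbounds}
|\nabla^kS_\e|\le C_k(\e+|y|)^{-k},\qquad S_\e(e^{i\omega}y)=e^{i\omega}S_\e(y),
\end{equation}
and $S_\e\to S_\star$ smoothly on compact subsets of $B_2\setminus\{0\}$. Let $\cL_\e=\Delta_y+N'(S_\e)$, and let $\cL_\e^*$ be its formal adjoint for the real $L^2$ pairing. The next lemma is the source of the logarithm in \eqref{introkey}.

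\begin{lemma}\label{lem:adjoint}
There are a constant $R_0$ and solutions $Z_1,Z_2$ of $\cL_\e^*Z=0$ in $B_2$ such that
\[
|Z_k|+(\e+|y|)|\nabla Z_k|\lesssim(\e+|y|)^{-1}
\]
and, for $R_0\e\le\ell\le1$ and $V\in\R^2$,
\begin{align}
\sum_{k=1,2}\Big|\int\zeta_\ell\,(V\cdot\nabla S_\e,Z_k)\,dy\Big|&\gtrsim|V|\log\frac\ell\e,\label{drag}\\
\sum_{k=1,2}\Big|\int\zeta_\ell\,(iV\cdot\nabla S_\e,Z_k)\,dy\Big|&\lesssim|V|.\label{magnus}
\end{align}
\end{lemma}

\begin{proof}
By scaling we may work with $S=fe^{i\chi}$ on $B_{2/\e}$.

1. Write $Z=S(a+ib)$ and $w=a+qb$. The adjoint equation becomes
\begin{equation}\label{adjsys}
\begin{split}
\Delta a+2\nabla\log f\cdot\nabla a-2\nabla\chi\cdot\nabla b+2q(1-f^2)b&=2f^2w,\\
\Delta b+2\nabla\log f\cdot\nabla b+2\nabla\chi\cdot\nabla a-2q(1-f^2)a&=0.
\end{split}
\end{equation}
Its smooth solutions of the form $Z=A_0(r)+A_2(r)e^{2i\theta}$ form a real space of dimension four, parametrized by $A_0(0)$ and $A_2''(0)$. For these solutions $b=\re(\hat b(r)e^{i\theta})$, and similarly for $a$ and $w$. The condition $\hat w(2/\e)=0$ consists of two real equations, so it has a nonzero solution $Z_1$. Normalize it by
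\begin{equation}\label{norm}
\sup\big((1+r)|Z_1|+(1+r)^2|\nabla Z_1|\big)=1 .
\end{equation}
Adding $q$ times the second equation in \eqref{adjsys} to the first gives $\hat w''-2\hat w=O(r^{-3})$ for $r\ge1$. With the boundary condition, this yields
\begin{equation}\label{wsmall}
|\hat w|+|\hat w'|\lesssim r^{-3}.
\end{equation}

2. The function $V\cdot\nabla S=S(\sigma+i\psi)$ solves the linearized equation. Here $\sigma=O(r^{-3})$, $\p_r\sigma=O(r^{-4})$, and
\[
\psi=r^{-1}\re(\nu Ve^{-i\theta}),\qquad \nu=m-i .
\]
Green's identity on $B_r$ reads
\[
\int_0^{2\pi}\Big[b\,\p_r\psi-\psi\,\p_rb+a\,\p_r\sigma-\sigma\,\p_ra+\frac{2m}r(\sigma b-\psi a)\Big]d\theta=0 .
\]
This holds for every $V\in\C$. Put $g=r\hat b$, substitute $a=w-qb$, and use \eqref{norm} and \eqref{wsmall}. We obtain
\[
rg'=\left(r\nu'/\nu+2qm\right)g+O(r^{-2}).
\]
By \eqref{odes} and Lemma~\ref{lem:profile}, $r\nu'=-q\nu\bar\nu+O(r^{-2})$. Hence $rg'=q\nu g+O(r^{-2})$. With $s=\log r$, the integrating factor is
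\[
I(r)=\exp\Big(q\int_1^r\nu\,\frac{dt}t\Big)=\cos(qs)e^{-iqs}+O(q).
\]
It is bounded above and below by \eqref{regime}. Consequently there is a constant $g_*=O(1)$ with
\begin{equation}\label{gasym}
g=g_*I+O(r^{-2}),\qquad (1+r)|Z_1|+(1+r)^2|\nabla Z_1|\lesssim|g_*|+r^{-1}.
\end{equation}

3. Suppose that $g_*\to0$ along a sequence. Then the supremum in \eqref{norm} is attained in a fixed ball. A subsequence of $Z_1$ converges to a nonzero solution of $\cL_0Z=0$ with $|Z|\lesssim r^{-2}$. This contradicts Proposition~\ref{prop:nondeg}, so $|g_*|\gtrsim1$.

4. Let $Z_2(y)=-iZ_1(iy)$, which replaces $g_*$ by $ig_*$. We have $(V\cdot\nabla S,Z_1)=f^2(\sigma a+\psi b)$ and $\nu I=-ie^{-2iqs}+O(q)$. Therefore, for $R=\ell/\e$,
\[
\int\zeta_R\,(V\cdot\nabla S,Z_1)\,dy=\pi\re\Big(-ig_*V\int_0^{\log R}e^{-2iqs}ds\Big)+O(|V|).
\]
The integral in $s$ has modulus $\sin(q\log R)/q\gtrsim\log R$, which proves \eqref{drag}. Finally, $(iV\cdot\nabla S,Z_1)=f^2(\sigma b+q\psi b-\psi w)$. Its integral is $O(|V|)$, by \eqref{wsmall} and because $|q|\log R\lesssim1$.
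\end{proof}

\section{Estimates near a straight scroll wave}\label{sec:linear}

From now on
\[
\alpha=\frac1{2-\vartheta}\in\left(\tfrac12,1\right),
\]
and we fix an exponent $P$ with $1-5/P>\alpha$. H\"older spaces are parabolic, so $W^{2,1}_P$ embeds compactly in $C^{1+\alpha}$ on bounded cylinders.

A point $a\in\R^3$ and a positively oriented orthonormal frame $\be=(e_1,e_2,e_3)$ define the \emph{straight scroll wave}
\[
x\mapsto S_\e\big((x-a)\cdot e_1+i(x-a)\cdot e_2\big).
\]
It is a stationary solution of \eqref{cgl} near its axis $a+\R e_3$. By \eqref{Sbounds}, a change of phase is the same as a rotation of the frame about $e_3$. The linearization of \eqref{cgl} at core scale, in the limit $\e\to0$, is
\begin{equation}\label{lin}
(1+i\beta)\p_t\phi=\cL_0\phi+\p_z^2\phi,\qquad (y,z)\in\R^2\times\R .
\end{equation}

\begin{lemma}\label{lem:interior}
There is $\delta_0>0$ with the following property. Let $v$ be a straight scroll wave, and suppose that $r$, the sum of $\e$ and the distance from $x_0$ to the axis, is at most $1$. Alternatively, let $v$ be a constant of modulus one and let $r\in[\e,1]$ be arbitrary. Let $Q$ and $Q'$ be the backward parabolic cylinders at $(x_0,t_0)$ of radii $r/4$ and $r/8$. Suppose that $u\in W^{2,1}_P(Q)$ and
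\[
(1+i\beta)\p_tu-\Delta u-N(u)=g,\qquad \omega:=\sup_Q\big(|u-v|+r^2|g|\big)\le\delta_0 .
\]
Then, in variables rescaled by $r$,
\begin{equation}\label{Lpest}
\|u-v\|_{W^{2,1}_P(Q')}+(r/\e)^2\big\||u|-|v|\big\|_{L^P(Q')}\lesssim\omega .
\end{equation}
If $g=0$, then at $(x_0,t_0)$, in the original variables,
\begin{equation}\label{ptest}
|\nabla^k\p_t^l(u-v)|\le C_{k,l}\,\omega r^{-k-2l},\qquad \big||u|-|v|\big|\lesssim\omega\e^2r^{-2}.
\end{equation}
For a solution $\phi$ of \eqref{lin}, with $r=1+|y_0|$ and $\omega=\sup_Q|\phi|$, the first bound in \eqref{ptest} holds for $\phi$. If $r\ge2$, then also $|\nabla^k\re(\phi/S_0)|\le C_k\omega r^{-2-k}$.
\end{lemma}

\begin{proof}
1. Let $\Lambda=\sigma+i\psi$ have compact support in $\R^3\times(-\infty,0]$. We claim that, uniformly in $M\ge0$,
\begin{equation}\label{maxreg}
\|\p_t\Lambda\|_P+\|\nabla^2\Lambda\|_P+M\|\sigma\|_P\lesssim\|(1+i\beta)\p_t\Lambda-\Delta\Lambda+M\sigma\|_P .
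\end{equation}
As a real system for $(\sigma,\psi)$, the operator has symbol
\[
\begin{pmatrix}\lambda+|\xi|^2+M&-\beta\lambda\\ \beta\lambda&\lambda+|\xi|^2\end{pmatrix}.
\]
Its determinant is $(1+\beta^2)\lambda^2+(2|\xi|^2+M)\lambda+|\xi|^2(|\xi|^2+M)$. The roots lie in a fixed sector strictly inside the left half plane. Their moduli are comparable to $|\xi|^2$ and $|\xi|^2+M$. For $\re\lambda\ge0$ the determinant is therefore comparable to $(|\lambda|+|\xi|^2)(|\lambda|+|\xi|^2+M)$.

It follows that the multipliers in \eqref{maxreg} are bounded. So are their derivatives under $\lambda\p_\lambda$ and $\xi_j\p_{\xi_j}$, uniformly in $M$. The Marcinkiewicz multiplier theorem gives \eqref{maxreg}. The solution operator is causal because no root has $\re\lambda>0$.

2. Fix a large constant $R$. If $r\le R\e$, then in rescaled variables $u-v$ solves a parabolic system with bounded coefficients, and the standard interior estimates apply. If $r>R\e$, put $\Lambda=\log(u/v)=\sigma+i\psi$ and $M=2r^2/\e^2$. In rescaled variables,
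\begin{multline}\label{logeq}
(1+i\beta)\p_t\Lambda-\Delta\Lambda+\tfrac M2(1+iq)|v|^2(e^{2\sigma}-1)\\
=2\nabla\log v\cdot\nabla\Lambda+\nabla\Lambda\cdot\nabla\Lambda+r^2g/u .
\end{multline}
The term containing $M$ differs from $M\sigma$ by $O(|q|+R^{-2}+\omega)M|\sigma|$. The coefficient $\nabla\log v$ is bounded with all its derivatives. By the Gagliardo-Nirenberg inequality, the quadratic term is bounded in $L^P$ by $C\omega(\|\nabla^2\Lambda\|_P+\omega)$.

Apply \eqref{maxreg} to cutoffs of $\Lambda$ on nested cylinders. If $R$ is large and $\delta_0$ and $\e$ are small, the terms above are absorbed by the usual iteration. This proves \eqref{Lpest}.

3. If $g=0$, differentiate \eqref{logeq} and repeat Step 2. Each new term containing $M$ is the product of $M$ times a lower derivative of $\sigma$, already bounded in $L^P$, and bounded factors. Thus all derivatives of $\Lambda$ and of $M\sigma$ are $O(\omega)$, and \eqref{ptest} follows. For \eqref{lin}, use $\Lambda=\phi/S_0$, which solves the linearization of \eqref{logeq}.
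\end{proof}

The infinitesimal rigid motions of the straight wave are
\[
J=(b+zb')\cdot\nabla S_0+icS_0,\qquad b,b'\in\R^2,\quad c\in\R .
\]
They solve \eqref{lin}.

\begin{lemma}\label{lem:liouville}
Let $\phi$ solve \eqref{lin} for $t\le0$, and put $r=1+|y|$. Suppose that for every $(z_1,t_1)$ there is an infinitesimal rigid motion $J$ such that
\[
|\phi-J|\le Cr^\alpha\qquad\text{for }|z-z_1|\le r,\quad t_1-r^2\le t\le t_1,
\]
with $C$ independent of $(z_1,t_1)$. Then $\phi$ is an infinitesimal rigid motion.
\end{lemma}

\begin{proof}
1. Let $v$ be $\p_t\phi$ or $\p_z^2\phi$. These operators annihilate every $J$. By Lemma~\ref{lem:interior}, $v$ and its derivatives are $O(r^{\alpha-2})$, uniformly in $(z,t)$. They are therefore bounded in $L^2(\R^2_y)$, whose norm and scalar product we denote by $\|\cdot\|$ and $[\cdot,\cdot]$.

Put $\mathsf e(z,t)=B(v)+\|\p_zv\|^2\ge0$. Since $v$ solves \eqref{lin},
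\[
\|\p_tv\|^2+\tfrac12\p_t\mathsf e=\p_z[\p_zv,\p_tv],\qquad
\mathsf e=\p_z[\p_zv,v]-[(1+i\beta)\p_tv,v].
\]
Let $\chi(z,t)$ be a cutoff adapted to $\{|z|<R,\ -R^2<t\le0\}$. Testing the two identities with $\chi^4$ and $\chi^2$ gives
\[
\iint\chi^4\|\p_tv\|^2\lesssim R^{-2}\iint\chi^2\mathsf e,\qquad
\iint\chi^2\mathsf e\lesssim\iint\chi^2\|\p_tv\|\|v\|+R .
\]
By Young's inequality, $\iint\chi^4\|\p_tv\|^2\lesssim R^{-1}$, so $\p_tv=0$. The second bound now reads $\int_{|z|<R}\mathsf e\,dz\lesssim R^{-1}$, so $B(v)=0$. As $B\ge0$, this means $\cL_0v=0$. Proposition~\ref{prop:nondeg} gives $v=0$.

2. Hence $\phi=\phi_0(y)+z\phi_1(y)$ with $\cL_0\phi_0=\cL_0\phi_1=0$. After subtracting the $J$ that belongs to $(0,0)$, we have $|\phi_0|\lesssim r^\alpha$ and $|\phi_1|\lesssim r^{\alpha-1}$. Thus $\phi_1$ is a combination of $\p_1S_0$ and $\p_2S_0$.

Write $\phi_0=S_0(\sigma+i\psi)$ for $|y|\ge1$. By Lemma~\ref{lem:interior},
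\[
\Delta\psi=-2\nabla\log f_0\cdot\nabla\psi-2\nabla\theta\cdot\nabla\sigma=O(r^{\alpha-4}).
\]
Since $\psi$ grows sublinearly, $\psi=c\log|y|+O(1)$ and $|y|\p_r\psi\to c$. Green's identity against $iS_0$ on large discs shows that $c=0$. So $\phi_0$ is bounded, and Proposition~\ref{prop:nondeg} applies.
\end{proof}

\section{Localization results}\label{sec:local}

We write $u=u_\e$. All functions of time are extended to $t<0$ by their initial values. Points of $\Sigma\times\R$ are denoted by $p=(z,t)$, and $d(p,p')=|z-z'|+|t-t'|^{1/2}$.

Near the origin $S_\e(y)=c_\e y+o(|y|)$, with $|c_\e|\simeq1/\e$. Consider a zero of $u$ at which $Du$ has rank two. The polar decomposition gives a unique positively oriented orthonormal frame $\be$ such that
\begin{equation}\label{frame}
Du\,e_3=0,\qquad y\mapsto c_\e^{-1}Du\,(y_1e_1+y_2e_2)\ \text{ is symmetric and positive}.
\end{equation}
For a family $\gamma(p)$ of such zeros, with frames $\be(p)$, we put
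\begin{gather*}
x_p(y)=\gamma(p)+y_1e_1(p)+y_2e_2(p),\\
Y_p(x)=(x-\gamma(p))\cdot e_1(p)+i(x-\gamma(p))\cdot e_2(p),\qquad S_p=S_\e(Y_p).
\end{gather*}
The small constant $\varrho$ in the next definition is fixed below. Implicit constants do not depend on it.

\begin{definition}\label{def:adm}
A time $\tau\in[0,T]$ is \emph{admissible} if $u$ exists on $[0,\tau]$ and there is a continuous family $\gamma(p)$, $t\le\tau$, of zeros of rank two with the following properties. The point $\gamma(p)$ lies on the normal disc of $\Gamma_t$ at $\gamma^\star(p)$, and
\begin{equation}\label{macro}
|\gamma-\gamma^\star|\le\varrho^2,\qquad|e_3-\bt|\le\tfrac1{10},\qquad
|u-u_\star|\le\tfrac{\delta_0}4\ \text{ where }\dist(x,\Gamma_t)\ge\varrho^2 .
\end{equation}
In addition $\E(\tau)\le1$, where the \emph{excess} $\E(\tau)$ is the supremum of the quotients
\begin{equation}\label{quot}
\frac{|\be(p)-\be(p')|}{d(p,p')^\alpha},\qquad
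\frac{|\gamma(z,t)-\gamma(z,t')|}{|t-t'|^{(1+\alpha)/2}},\qquad
\frac{|u(x_p(y),t)-S_\e(y)|}{(\e+|y|)^\alpha}
\end{equation}
over $t,t'\le\tau$, $d(p,p')\le\varrho$, $|t-t'|\le\varrho^2$ and $|y|\le\varrho$.
\end{definition}

The limit and the initial data are more regular than this definition requires.

\begin{lemma}\label{lem:data}
\textup{(i)} The map $u_\star$ of Theorem~\ref{thm:phase} exists, is unique, and satisfies \eqref{source}. There is a frame $\be^\star(p)$, Lipschitz for $d$ and with $e_3^\star=\bt$, such that
\[
|u_\star(\gamma^\star(p)+y_1e_1^\star+y_2e_2^\star,t)-S_\star(y)|\lesssim|y|.
\]
\textup{(ii)} The zero set of $u(0)$ is a normal graph over $\Gamma_0$. At $t=0$, for small $|y|$,
\[
|\gamma-\gamma^\star|\lesssim\e^2,\quad|\be-\be^\star|\lesssim\e,\quad|\p_z\be|\lesssim1,\quad
|u(x_p(y))-S_\e(y)|\lesssim\e+|y| .
\]
Furthermore,
\begin{equation}\label{residual}
|\Delta u(0)+N(u(0))|\lesssim(\e+\dist(x,\Gamma_0))^{-1}.
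\end{equation}
\end{lemma}

\begin{proof}
(i) In the tube, $\nabla Y_j\cdot\nabla Y_k=\delta_{jk}+O(|Y|^2)$, where $Y=Y_1+iY_2$. Equation \eqref{csf} gives $(\p_t-\Delta)Y=O(|Y|)$. Hence the heat operator maps $\arg Y$ and $\log|Y|$ to bounded functions off $\Gamma_t$. The same is then true of the phase of $U_\star$.

We may thus define $\psi_\star$ by solving the heat equation with a bounded source and data $\psi_0$. This solution is Lipschitz for the parabolic distance. We obtain $\be^\star$ by rotating $(n_1,n_2)$ through the angle $-\psi_\star(\gamma^\star(p),t)$.

For uniqueness, cut off $-\log|Y|$ and add $C(1+t)$. The result is a positive supersolution that is infinite on $\Gamma_t$. The maximum principle then shows that the difference of two solutions vanishes. Computing the flux of $j(u_\star)$ through thin tubes gives \eqref{source}.

(ii) The zeros solve $S_\e(Y)=-\eta_\e$, where $|\nabla^k\eta_\e|\lesssim\e^{1-k}$. By the implicit function theorem they form a graph on which $|Y|\lesssim\e^2$ and $|\p_zY|\lesssim\e$. Along this graph $c_\e^{-1}Du$ equals $e^{i\psi_0}DY+O(\e)$ and has bounded $z$-derivative. This gives the bounds on $\be$. The remaining estimates follow from \eqref{data}, \eqref{Sbounds} and the equation for $S_\e$.
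\end{proof}

We take $\varrho$ so small that the quotients \eqref{quot} are at most $\frac12$ for the initial data, and also for $(\gamma^\star,\be^\star,u_\star,S_\star)$ with $\e=0$. In particular $\tau=0$ is admissible.

Let $\tau$ be admissible. Then $\p_z\gamma=|\p_z\gamma|e_3$. Differentiating $(\gamma-\gamma^\star)\cdot\p_z\gamma^\star=0$ expresses $|\p_z\gamma|$ as a smooth positive function of $p$, $\gamma$ and $e_3$. For $d=d(p,p')\le\varrho$ we therefore have
\begin{equation}\label{taylor}
|\p_z\gamma(p')-\p_z\gamma(p)|\lesssim d^\alpha,\qquad
|\gamma(p')-\gamma(p)-(z'-z)\p_z\gamma(p)|\lesssim d^{1+\alpha}.
\end{equation}

\begin{lemma}\label{lem:compare}
There is $c>0$ with the following property. Let $\tau$ be admissible, $p=(z,t)$ and $t,t'\le\tau$. Put
\[
r=\e+|Y_p(x)|,\qquad D=r+|x-\gamma(p)|+|t-t'|^{1/2}.
\]
If $D\le c\varrho$ and $D^{1+\alpha}\le cr$, then $r\simeq\e+\dist(x,\gamma(\Sigma,t'))$ and
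\begin{equation}\label{compare}
|u(x,t')-S_p(x)|\lesssim D^{1+\alpha}/r .
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma(p')$ be a point of the filament at time $t'$ nearest to $x$. Then $x$ lies on the normal disc at $p'$, and $d(p,p')\lesssim D$. By \eqref{taylor} and the H\"older bound on $\be$, we have $|Y_p(x)-Y_{p'}(x)|\lesssim D^{1+\alpha}$. Hence $\e+|Y_{p'}(x)|\simeq r$, and \eqref{Sbounds} gives $|S_p(x)-S_{p'}(x)|\lesssim D^{1+\alpha}/r$. The third quotient in \eqref{quot} gives $|u(x,t')-S_{p'}(x)|\lesssim r^\alpha$.
\end{proof}

The extended function $u$ solves \eqref{cgl} with a source that vanishes for $t>0$ and is bounded by \eqref{residual} for $t<0$. We decrease $\varrho$ so that, on cylinders where $D\simeq r\le c\varrho$, Lemma~\ref{lem:interior} applies with
\begin{equation}\label{whitney}
v=S_p,\qquad\omega\lesssim r^\alpha .
\end{equation}
Farther from the filament, \eqref{macro} lets us apply it with $v$ constant, on cylinders of a small size independent of $\e$. In particular $u$ is bounded and is $C^1$-close to $S_p$ at core scale. Its zero set is exactly $\gamma(\Sigma,t)$.

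\section{Quantitative bounds on the filament velocity}\label{sec:velocity}

Fix $K\in C_c^\infty((-1,1)\times(0,1))$, even in $z$ and with integral one. For a function $F(z,t)$, let $F_\ell$ be its convolution with $\ell^{-3}K(z/\ell,t/\ell^2)$. This uses only earlier times. We apply it to $\gamma$ through a local lift to $\R^3$. If $F\in C^\lambda$ with $\lambda\in\{\alpha,1+\alpha\}$, and $\D\in\{\p_t,\p_z^2\}$, then
\begin{equation}\label{moll}
|F_\ell-F|\lesssim\ell^\lambda,\qquad|\D F_\ell|\lesssim\ell^{\lambda-2}.
\end{equation}

\begin{theorem}\label{thm:velocity}
Let $\tau$ be admissible, let $R_0\e\le\ell\le c\varrho$ for a small constant $c$, and let $2\ell^2\le t_0\le\tau$. The normal velocity $V_\ell$ and the curvature vector $\kappa_\ell$ of $\gamma_\ell(\cdot,t_0)$ satisfy
\begin{equation}\label{key}
|V_\ell-\kappa_\ell|\lesssim\frac{\ell^{\alpha-1}}{\log(\ell/\e)}+\ell^{2\alpha-1}.
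\end{equation}
\end{theorem}

Fix $p_0=(z_0,t_0)$ and write $\avg F=F_\ell(p_0)$. We need to average the product of a H\"older function with a derivative of another. The telescoping argument below is the one behind Young's integral; see \cite{OW} for the parabolic setting.

\begin{lemma}\label{lem:young}
Let $G$ and $F$ be bounded in $C^\alpha$ and $C^\lambda$, with $\lambda$ and $\D$ as in \eqref{moll}. For $0<r\le3\ell$,
\[
\big|\avg{G_r\,\D F_r}-G(p_0)\,\D F_\ell(p_0)\big|\lesssim r^\lambda\ell^{-2}+
\begin{cases}\ell^{2\alpha-1},&\lambda=1+\alpha,\\ r^{2\alpha-2},&\lambda=\alpha.\end{cases}
\]
\end{lemma}

\begin{proof}
If $G$ is constant, move $\D$ onto the kernel and use $|F_r-F|\lesssim r^\lambda$. We may therefore assume $G(p_0)=0$. Then $|G_\rho|\lesssim\ell^\alpha$ on the support of the kernel for $\rho\lesssim\ell$. For such $\rho$,
\[
G_\rho\D F_\rho-G_{2\rho}\D F_{2\rho}=(G_\rho-G_{2\rho})\D F_\rho+G_{2\rho}\D(F_\rho-F_{2\rho}).
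\]
The first term is $O(\rho^{\alpha+\lambda-2})$. After integration by parts, the average of the second is bounded by
\[
\rho^\lambda(\rho^{\alpha-2}+\rho^{\alpha-1}\ell^{-1}+\ell^{\alpha-2})\lesssim\rho^{\alpha+\lambda-2}.
\]
Sum over $\rho=2^jr$ until $\rho\simeq\ell$, where $G_\rho\D F_\rho=O(\ell^{\alpha+\lambda-2})$ directly. The exponent $\alpha+\lambda-2$ is positive in the first case and negative in the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:velocity}]
Let $p=(z,t)$ lie in the support of the kernel, let $|y|\le2\ell$, and put $r=\e+|y|$. The cylinders of \eqref{whitney} then lie in $\{t>0\}$. So near $x_p(y)$,
\begin{equation}\label{close}
|\nabla^k\p_t^l(u-S_p)|\lesssim r^{\alpha-k-2l},\qquad\big||u|-|S_p|\big|\lesssim\e^2r^{\alpha-2}.
\end{equation}
The restriction $w_p(y)=u(x_p(y),t)$ to the normal plane solves
\begin{equation}\label{slice}
\Delta_yw_p+N(w_p)=\mathcal G_p(y):=\big[(1+i\beta)\p_tu-D^2u(e_3,e_3)\big](x_p(y),t).
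\end{equation}

1. We first show that, for each $p$ and $k=1,2$,
\begin{equation}\label{solv}
\Big|\int\zeta_\ell\,(\mathcal G_p,Z_k)\,dy\Big|\lesssim\ell^{\alpha-1}.
\end{equation}
For $|y|\ge\e$ let $\Lambda=\log(w_p/S_\e)=\sigma+i\psi$, and put
\[
\phi=\zeta_\e(w_p-S_\e)+(1-\zeta_\e)S_\e\Lambda .
\]
Then $|\phi|\lesssim r^\alpha$. We claim that
\begin{equation}\label{quadratic}
\mathcal G_p=\cL_\e\phi+O(r^{2\alpha-2}).
\end{equation}
For $|y|\le2\e$ this follows by Taylor expansion from \eqref{close}. For $|y|\ge2\e$ we have the identity
\[
\frac{\mathcal G_p}{w_p}-\frac{\cL_\e(S_\e\Lambda)}{S_\e}
=\nabla\Lambda\cdot\nabla\Lambda-\frac{1+iq}{\e^2}|S_\e|^2(e^{2\sigma}-1-2\sigma).
\]
Its right side is $O(r^{2\alpha-2})$ by \eqref{close}. Since $\mathcal G_p=O(r^{\alpha-2})$ and $w_p-S_\e=O(r^\alpha)$, the claim follows.

Now pair \eqref{quadratic} with $\zeta_\ell Z_k$. As $\cL_\e^*Z_k=0$, the linear term contributes
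\[
\int(\phi,Z_k\Delta\zeta_\ell+2\nabla\zeta_\ell\cdot\nabla Z_k)\,dy=O(\ell^{\alpha-1}).
\]
The error contributes $O(\int_{B_{2\ell}}r^{2\alpha-3}dy)=O(\ell^{2\alpha-1})$, because $\alpha>\frac12$. This proves \eqref{solv}.

2. Fix $y$. We rewrite $\mathcal G_p(y)$ in terms of derivatives in $z$ and $t$. Smooth the evaluation point at scale $r$:
\[
\Phi(p)=\gamma_r(p)+y_1e_{1,r}(p)+y_2e_{2,r}(p),\qquad W(p)=u(\Phi(p),t).
\]
By \eqref{taylor} and \eqref{moll},
\[
|\Phi-x_p(y)|\lesssim r^{1+\alpha},\qquad|\p_z\Phi-\p_z\gamma|\lesssim r^\alpha,\qquad
|\p_t\Phi|+|\p_z^2\Phi|\lesssim r^{\alpha-1}.
\]
The function $S_p$ is independent of time and of the direction $e_3$. So \eqref{close} gives
\[
|\nabla\p_tu|+|D^3u(e_3,e_3,\cdot)|\lesssim r^{\alpha-3},\qquad
|D^2u(e_3,\cdot)|\lesssim r^{\alpha-2},\qquad|D^2u|\lesssim r^{-2}.
\]
In \eqref{slice} we may therefore replace $x_p(y)$ by $\Phi$, and $e_3$ by $\p_z\Phi/|\p_z\Phi|$, with an error $O(r^{2\alpha-2})$. At the point $(\Phi,t)$,
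\[
\p_tu=\p_tW-Du\,\p_t\Phi,\qquad D^2u(\p_z\Phi,\p_z\Phi)=\p_z^2W-Du\,\p_z^2\Phi,
\]
and
\[
Du=\sum_{j=1,2}\p_jS_\e(y)\,e_j(p)+O(r^{\alpha-1}).
\]
These formulas and \eqref{close} also show that $\p_z^k(W-S_\e(y))=O(r^{\alpha-k})$ for $k\le2$.

Put $A=|\p_z\gamma|^{-2}\in C^\alpha$. Replacing each $C^\alpha$ coefficient by its mollification at scale $r$ again costs $O(r^{2\alpha-2})$. We arrive at
\begin{equation}\label{expansion}
\begin{split}
\mathcal G_p(y)={}&(1+i\beta)\p_tW-A_r\p_z^2W+O(r^{2\alpha-2})\\
&-\sum_{j=1,2}\p_jS_\e(y)\big[(1+i\beta)\,e_{j,r}\cdot\p_t\Phi-(Ae_j)_r\cdot\p_z^2\Phi\big].
\end{split}
\end{equation}

3. The terms of \eqref{expansion} can be as large as $r^{\alpha-2}$, which would contribute $\e^{\alpha-1}$ when paired with $Z_k$. Their averages are much smaller. Integrating by parts once,
\[
|\avg{\p_tW}|\lesssim r^\alpha\ell^{-2},\qquad
|\avg{A_r\p_z^2W}|\lesssim r^{\alpha-1}\ell^{-1}+r^{2\alpha-2}.
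\]
The second line of \eqref{expansion} splits according to the definition of $\Phi$. For the part containing $y_ne_{n,r}$, use $|y||\nabla S_\e|\lesssim1$ and Lemma~\ref{lem:young} with $\lambda=\alpha$. Its average is $O(\ell^{\alpha-2}+r^{2\alpha-2})$. For the part containing $\gamma_r$, use Lemma~\ref{lem:young} with $\lambda=1+\alpha$.

Define $V,H\in\R^2$ by
\[
V_j=e_j(p_0)\cdot\p_t\gamma_\ell(p_0),\qquad H_j=A(p_0)\,e_j(p_0)\cdot\p_z^2\gamma_\ell(p_0).
\]
Since $r\le3\ell$, the estimates above combine to give
\begin{equation}\label{averaged}
\avg{\mathcal G(y)}=-(V-H)\cdot\nabla S_\e(y)-i\beta V\cdot\nabla S_\e(y)
+O\Big(\frac{r^{\alpha-1}}\ell+\frac{\ell^{2\alpha-1}}r\Big).
\end{equation}

4. Average \eqref{solv} over $p$ and insert \eqref{averaged}. By \eqref{magnus} and $|V|\lesssim\ell^{\alpha-1}$, the term containing $\beta$ contributes $O(\ell^{\alpha-1})$. Using \eqref{drag}, we find
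\[
|V-H|\log\frac\ell\e\lesssim\ell^{\alpha-1}+\ell^{2\alpha-1}\log\frac\ell\e .
\]
Finally $\p_z\gamma_\ell(p_0)=\p_z\gamma(p_0)+O(\ell^\alpha)$. Hence $|V_\ell-\kappa_\ell|=|V-H|+O(\ell^{2\alpha-1})$, and \eqref{key} follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:motion} and~\ref{thm:phase}}\label{sec:proof}

We show that at an admissible time every inequality in Definition~\ref{def:adm} is strict. The conditions \eqref{macro} are treated first, and then the excess.

\subsection{Growth of the position error}

\begin{proposition}\label{prop:position}
If $\tau$ is admissible, then $|\gamma-\gamma^\star|\lesssim\logep^{-\vartheta}$ for $t\le\tau$.
\end{proposition}

\begin{proof}
We use the squared distance $\eta=\frac12\dist(x,\Gamma_t)^2$, following Ambrosio-Soner \cite{AS}. Let $\mathsf y$ be the displacement of $x$ from the nearest point of $\Gamma_t$, and $\kappa$ the curvature vector there. Then $\p_t\eta=-\mathsf y\cdot\kappa$. The eigenvalues of $D^2\eta$ are $1$, $1$ and $-\mathsf y\cdot\kappa/(1-\mathsf y\cdot\kappa)$. Near $\Gamma_t$, for every unit vector $v$, this gives
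\begin{equation}\label{barrier}
\p_t\eta-D^2\eta(v,v)\le\frac{(\mathsf y\cdot\kappa)^2}{1-\mathsf y\cdot\kappa}\lesssim\eta .
\end{equation}

Take $\ell=\logep^{-1/\alpha}$. Then Theorem~\ref{thm:velocity} gives $|V_\ell-\kappa_\ell|\lesssim\logep^{-\vartheta}$. Let $M(t)=\max_z\eta(\gamma_\ell(z,t),t)$. At a maximum point $\nabla\eta$ is normal to the curve, and $D^2\eta(v,v)+\nabla\eta\cdot\kappa_\ell\le0$ for the unit tangent $v$. With \eqref{barrier} we get
\[
M'\le CM+C\logep^{-\vartheta}\sqrt M\qquad\text{for a.e. }t\in[2\ell^2,\tau].
\]
For $t\le2\ell^2$, Lemma~\ref{lem:data} and \eqref{taylor} give $\sqrt M\lesssim\ell^{1+\alpha}$. Gronwall's inequality and $|\gamma-\gamma_\ell|\lesssim\ell^{1+\alpha}$ finish the proof.
\end{proof}

By interpolation with \eqref{taylor}, $\p_z\gamma-\p_z\gamma^\star\to0$ and $e_3-\bt\to0$, uniformly over all admissible times.

\begin{proposition}\label{prop:outer}
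Let $\e\to0$, and let $\tau_\e$ be admissible. Then $\be-\be^\star\to0$ uniformly for $t\le\tau_\e$. For every $\rho>0$, $u-u_\star\to0$ uniformly on $\{t\le\tau_\e,\ \dist(x,\Gamma_t)\ge\rho\}$.
\end{proposition}

\begin{proof}
Pass to a subsequence with $\tau_\e\to\tau$. The frames are equicontinuous. By \eqref{Lpest}, away from $\Gamma_t$ the maps $u$ are locally bounded in $W^{2,1}_P$, and $\e^{-2}(1-|u|^2)$ is locally bounded in $L^P$. So we may assume that $\be\to\bar\be$ and $u\to\bar u$ in the asserted sense, with $|\bar u|=1$ and $\bar u(0)=u_\star(0)$.

Locally $u=e^{\sigma+i\chi}$, and for $t>0$
\[
\p_t\chi+\beta\p_t\sigma=\Delta\chi+2\nabla\sigma\cdot\nabla\chi+q\e^{-2}(1-|u|^2).
\]
Since $\sigma\to0$ and $q\to0$, the phase of $\bar u$ solves the heat equation off $\Gamma_t$. The third quotient in \eqref{quot} gives
\[
|\bar u(\gamma^\star+y_1\bar e_1+y_2\bar e_2,t)-S_\star(y)|\le|y|^\alpha .
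\]
Hence $\bar u/U_\star$ extends continuously across $\Gamma_t$. It has a continuous phase on $\T^3\times[0,\tau]$ that starts from $\psi_0$. The uniqueness in Lemma~\ref{lem:data} gives $\bar u=u_\star$. The last display then forces $\bar\be=\be^\star$.
\end{proof}

\subsection{Improved bounds on the excess}

\begin{proposition}\label{prop:excess}
For small $\e$, every admissible time $\tau$ satisfies $\E(\tau)\le\frac34$.
\end{proposition}

\begin{proof}
1. Suppose that one of the quotients \eqref{quot} exceeds $\frac34$ along a sequence $\e\to0$. Let $p_0=(z_0,t_0)$ be its point, or the later of its two points. Let $\ell$ be its scale, that is, $\e+d(p,p')$ for the first two quotients and $\e+|y|$ for the third.

By Propositions~\ref{prop:position} and~\ref{prop:outer}, quotients at scales bounded below converge to those of the limit, which are at most $\frac12$. Hence $\ell\to0$.

Use coordinates with origin $\gamma(p_0)$ and axes $\be(p_0)$. Multiply the parameter $z$ by a constant so that $|\p_z\gamma(p_0)|=1$. Below we pass to subsequences freely and consider only times $t\le t_0$.

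2. Suppose that $\ell/\e$ is bounded. Put
\[
\phi_\e(x,t)=\e^{-\alpha}e^{i\varphi(1/\e)}(u-S_{p_0})(\e x,t_0+\e^2t).
\]
By \eqref{compare} and \eqref{Lpest}, $\phi_\e$ is locally bounded in $W^{2,1}_P$. It converges in $C^{1+\alpha}_{loc}$ to some $\phi$. In the equation for $\phi_\e$, the nonlinear terms are locally $O(\e^\alpha)$ and the source \eqref{residual} is $O(\e^{1-\alpha})$. So $\phi$ solves \eqref{lin} for $t\le0$.

Let $p=(z_0+\e z_1,t_0+\e^2t_1)$. By \eqref{taylor} and the bound on $\be$, the difference $S_p-S_{p_0}$, rescaled in the same way, converges to an infinitesimal rigid motion $J$. Estimate \eqref{compare} at $p$ gives the hypothesis of Lemma~\ref{lem:liouville}. Therefore $\phi=(b+zb')\cdot\nabla S_0+icS_0$.

Now $u$ vanishes at $\gamma(p_0)$, which gives $b=0$. The two conditions in \eqref{frame} give $b'=0$ and $c=0$. Thus $\phi_\e\to0$ in $C^{1+\alpha}_{loc}$, and the third quotient tends to zero at scales $O(\e)$. By the implicit function theorem and the smoothness of the polar decomposition, so do the first two. This is a contradiction.

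3. Suppose that $\ell/\e\to\infty$. For $p=(z_0+\ell z,t_0+\ell^2t)$ define
\[
h(z,t)=\lim\ell^{-1-\alpha}\big(\gamma(p)-\ell z\,e_3(p_0)\big),\qquad
\chi(z,t)=\lim\ell^{-\alpha}e_1(p)\cdot e_2(p_0).
\]
Both limits are locally uniform, and so is that of $\p_zh$. They satisfy
\[
|h|\lesssim(|z|+|t|^{1/2})^{1+\alpha},\qquad|\chi|\lesssim(|z|+|t|^{1/2})^{\alpha}.
\]
Expanding the identity $(\gamma-\gamma^\star)\cdot\bt=0$ at $p_0$, and using $e_3-\bt\to0$, shows that $h$ has no third component.

Let $t_*=-\lim t_0/\ell^2\in[-\infty,0]$ be the rescaled initial time. Apply Theorem~\ref{thm:velocity} at scale $\rho\ell$, with $\rho>0$ fixed, and multiply by $\ell^{1-\alpha}$. The right side tends to zero because $\log(\ell/\e)\to\infty$. So the mollification of $h$ at scale $\rho$ solves the heat equation for $t>t_*+2\rho^2$. Letting $\rho\to0$ gives $\p_th=\p_z^2h$ for $t>t_*$.

For $t\le t_*$, Lemma~\ref{lem:data}(ii) shows that $h$ is affine in $z$ and independent of $t$. Being continuous, $h$ solves the heat equation for all $t\le0$. Its growth is subquadratic, so it is affine in $z$ and independent of $t$. The bound near the origin then gives $h=0$.

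4. By \eqref{compare} and \eqref{Lpest}, the functions
\[
\ell^{-\alpha}\log(u/S_{p_0})(\ell x,t_0+\ell^2t)
\]
are bounded in $W^{2,1}_P$ on compact sets off the axis. Their real parts are $O(\e^2/\ell^2)$ in $L^P$ there. So they converge locally uniformly off the axis to $i\psi$, with $\psi$ real. Take the imaginary part of \eqref{logeq}. Since $q\to0$, $|S_{p_0}|\to1$, and the rescaled source is $O(\ell^{1-\alpha})$, the function $\psi$ solves the heat equation off the axis.

Because $h=0$, for fixed $y\ne0$ we have
\[
Y_{p_0}(x_p(\ell y))=\ell y\big(1+i\ell^\alpha\chi+o(\ell^\alpha)\big).
\]
By \eqref{Sbounds} and the third quotient at $p$, it follows that
\[
|\psi(y,z,t)+\chi(z,t)|\le|y|^\alpha .
\]
So $\psi$ is locally bounded near the axis. The axis has codimension two and is removable. Thus $\psi$ solves the heat equation on $\R^3\times(-\infty,0]$ with sublinear growth, and it is constant. Since $\chi(0,0)=0$, we get $\psi=0$ and $\chi=0$.

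The rescaled increments of the frame are determined by $\p_zh$ and $\chi$. The rescaled increments of $\gamma$ in time are those of $h$. The third quotient at $p_0$ converges to $|\psi|/|y|^\alpha$. All three quotients therefore tend to zero at scale $\ell$, which is again a contradiction.
\end{proof}

\subsection{Continuity argument}

\begin{proof}[Proof of Theorems~\ref{thm:motion} and~\ref{thm:phase}]
Let $\e$ be small, and let $\tau$ be the supremum of the admissible times. On $[0,\tau)$ the solution is bounded, so it extends beyond $\tau$ if $\tau<T$. By \eqref{whitney} and \eqref{Lpest}, its zeros remain of rank two up to time $\tau$. Hence $\tau$ is admissible.

Propositions~\ref{prop:position}, \ref{prop:outer} and~\ref{prop:excess} show that all the inequalities of Definition~\ref{def:adm} are strict at time $\tau$. Suppose that $\tau<T$. The implicit function theorem continues $\gamma$ past $\tau$. For fixed $\e$ the solution belongs to $C^{1+\alpha'}$ with $\alpha'=1-5/P>\alpha$. The first two quotients in \eqref{quot} therefore vanish on the diagonal, and $\E$ is continuous in time. Slightly later times are then admissible, contrary to the choice of $\tau$.

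Thus $T$ is admissible. Theorem~\ref{thm:motion} follows from Proposition~\ref{prop:position}, the remark after it, and $\E(T)\le1$. Theorem~\ref{thm:phase} follows from Proposition~\ref{prop:outer} and Lemma~\ref{lem:data}(i).
\end{proof}

\end{document}
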